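\documentclass[10pt]{iopart}

\usepackage{amsfonts}
\usepackage{enumerate}

\newcommand{\Rl}{\mathbb{R}}
\newcommand{\Cx}{\mathbb{C}}
\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\Bs}{\mathcal{B}}
\newcommand{\Es}{\mathcal{E}}
\newcommand{\Gv}{\mathcal{G}}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}

\begin{document}

\title[Absence of Metastable Branches in Lattice Models]
      {Absence of Metastable Branches in Lattice Models of Statistical Mechanics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Zamparo \cite{Zamparo} has determined where the rate functions of renewal models are analytic and where they have affine stretches. In those models one branch of the free energy continues analytically through the phase transition. Andreev and Fisher predicted in the 1960s that such metastable branches do not exist when forces have short range, and this has been proved for two-phase models at low temperature. Here we treat all lattice models with finitely many spin values and finite interactions of finite range, in every dimension $d\ge2$ and at every temperature. We prove that the pressure, as a function of the finitely many couplings of a somewhat larger range, cannot be continued analytically across any phase transition, whatever its order. Even a continuation through complex values of the field can only return the equilibrium pressure. If a phase is smooth up to the transition, then its Taylor series diverges along almost every finite-range field. With no smoothness hypothesis, we prove that at every point of phase coexistence a generic exponentially decaying field produces a singularity at least as strong as the $(k!)^{d/(d-1)}$ growth of derivatives predicted by droplet theory. The corresponding rate function cannot be continued into its affine stretch. The singularity of the pressure also occurs for a prescribed field in a generic model. Finally, we apply the method to Mayer's theory of condensation for continuum fluids.
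\end{abstract}

\maketitle

\section{Introduction}

A {\it metastable branch} is an analytic continuation of the pressure of a phase beyond the point where that phase ceases to be stable. Such branches describe supersaturated vapors in the theory of van der Waals and occur throughout mean-field theory. Whether they exist for short-range forces is a question that goes back to the theories of condensation of Mayer \cite{Mayer} and of Yang and Lee \cite{YangLee}. Andreev \cite{Andreev} and Fisher \cite{Fisher} argued that they do not, because rare large droplets of the competing phase create a singularity exactly at the transition. Langer \cite{Langer} proposed to recover a metastable pressure by going around this singularity in the complex plane. In the language of large deviations, the question is whether the strictly convex part of a rate function can be continued into an adjacent affine stretch. The cluster model of Fisher and Felderhof \cite{FisFel} is a solvable testing ground for these ideas. Zamparo \cite{Zamparo,Zamparo2} has identified it with a renewal model and has described the analytic pieces and the affine stretches of the rate functions of all such models, remarking that little of this kind is available for other lattice systems.

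The general rigorous result on the problem is due to Lanford and Ruelle \cite{LanRue}. It says that an equilibrium state cannot be continued into a metastable {\it probability measure}, which leaves open the continuation of the pressure and of the correlation functions. Kunz and Souillard \cite{KunSou} established the droplet singularity in percolation. Isakov proved it for the Ising model at low temperature \cite{Isakov} and later for certain lattice gases \cite{Isakov2}. Friedli and Pfister extended his theorem, still at low temperature, to all finite-range models with two periodic ground states that satisfy the Peierls condition \cite{FriPfi} and to Kac potentials \cite{FriPfi2}. These proofs rest on a detailed analysis of contour expansions. For recent work on droplets and exact solutions of the Ising model see \cite{LuoTian}, and for analyticity away from phase transitions see \cite{Ott,DAlGas}. We know of no earlier theorem that excludes metastable branches for arbitrary finite-range models.

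This paper supplies such theorems, without using contours, correlation inequalities, symmetries, or decay of correlations. Theorem \ref{th:finite} states that the pressure of any finite-range model in dimension $d\ge2$, regarded as a function of finitely many couplings, has no metastable branch at any phase transition. Theorem \ref{th:taylor} states that its Taylor series at the transition, when there is one, diverges along almost every finite-range field. Theorems \ref{th:field} and \ref{th:model} concern the pressure as a function of a single variable and reach the exponent $d/(d-1)$ of droplet theory, for every model with a generic field and for every field with a generic model. This generality has a price. We do not decide whether an exceptional model can have a metastable branch along one exceptional field when all other couplings are frozen. For this reason our results do not contain those of \cite{Isakov,FriPfi}.

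Sect.\ \ref{sec:models} sets up lattice models and their large deviation principles. Sect.\ \ref{sec:meta} recalls how metastable branches arise in solvable models and defines droplet singularities. The theorems are obtained in Sect.\ \ref{sec:main}, which ends with the application to fluids. The appendices contain the longer proofs and the classical tools from complex analysis that we need.

\section{Lattice Models, Extensive Observables, and Large Deviations}
\label{sec:models}

This section fixes the notation and collects standard facts, which can be found in \cite{Georgii,Ruelle}. Distances in $\Zd$ refer to the maximum norm. The letter $C$ denotes finite constants that do not depend on the size $n$ of the system and may change from line to line.

\subsection{Lattice Models}

Throughout the paper $d\ge2$ and spins take values in a finite set $\mathcal{A}$ with at least two elements, two of which are called $0$ and $1$. An {\it observable} is a continuous real function on $\mathcal{A}^{\Zd}$. For $r\ge1$, let $\Bs_r$ be the finite-dimensional space of observables that depend only on the spins in $\{-r,\ldots,r\}^d$, and let $\Bs_r^{\Cx}$ be its complexification. An observable is {\it local} if it lies in some $\Bs_r$. We write $(\theta_x\sigma)_y:=\sigma_{x+y}$, $S_\Lambda\varphi:=\sum_{x\in\Lambda}\varphi\circ\theta_x$, and $\Lambda_n:=\{0,\ldots,n-1\}^d$.

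A translation-invariant finite-range model is specified by some $\varphi\in\Bs_r$, with $-\varphi$ the energy per site in units of $k_BT$. Given a finite set $\Lambda$, let $H_\Lambda\varphi$ be the sum of $\varphi\circ\theta_x$ over the sites $x$ within distance $r$ of $\Lambda$. The {\it partition function} with boundary condition $\eta$ is
\[
Z_\Lambda^\eta(\varphi):=\sum_{\sigma\,:\,\sigma=\eta\ {\rm off}\ \Lambda}e^{H_\Lambda\varphi(\sigma)},
\]
an entire function on $\Bs_r^{\Cx}$. An {\it equilibrium state} of $\varphi$ is a translation-invariant probability measure whose conditional probabilities in every finite $\Lambda$, given $\eta$ outside, are $e^{H_\Lambda\varphi}/Z_\Lambda^\eta(\varphi)$. The {\it pressure}
\[
P(\varphi):=\lim_{n\uparrow\infty}\frac{1}{n^d}\ln\sum_{\sigma\,:\,\sigma=\eta\ {\rm off}\ \Lambda_n}e^{S_{\Lambda_n}\varphi(\sigma)}
\]
exists for every observable, does not depend on $\eta$, is convex, and satisfies $|P(\varphi)-P(\varphi')|\le\|\varphi-\varphi'\|_\infty$. Every local $\varphi$ has an equilibrium state, and each equilibrium state $\mu$ is tangent to the pressure:
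\begin{equation}
P(\varphi+g)\ge P(\varphi)+\mu(g)\qquad\mbox{for every observable }g.
\label{tangent}
\end{equation}
Cutting a large cube into translates of $\Lambda_n$ shows that, for any cube $\Lambda$ of side $n$ and any $\eta$,
\begin{equation}
\big|\ln Z_\Lambda^\eta(\varphi)-n^dP(\varphi)\big|\le C\|\varphi\|_\infty n^{d-1},
\label{finitesize}
\end{equation}
where $C$ depends only on $d$ and $r$. By conditioning on the spins outside $\Lambda_n$ we deduce that for all $g\in\Bs_r$
\begin{equation}
\fl\qquad
\Big|\ln\mu\big(e^{S_{\Lambda_n}g}\big)-n^d\big[P(\varphi+g)-P(\varphi)\big]\Big|\le C\big(\|\varphi\|_\infty+\|g\|_\infty\big)n^{d-1}.
\label{laplace}
\end{equation}

\subsection{Extensive Observables and Large Deviation Principles}

Fix any $\lambda>0$. Let $\Es$ be the Banach space of families $\psi=(\psi_X)$, indexed by the nonempty finite sets $X\subset\Zd$, such that $\psi_X$ is a real function of the spins in $X$ and
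\[
\|\psi\|:=\sum_Xe^{\lambda|X|+\lambda\,{\rm diam}(X\cup\{0\})}\,\|\psi_X\|_\infty<\infty.
\]
We also write $\psi$ for the observable $\sum_X\psi_X$, so that $\|\psi\|_\infty\le\|\psi\|$. Families with finitely many nonzero terms are dense and give local observables. The weight $e^{\lambda|X|}$ ensures that the pressure is analytic on $\Es$ at high temperature \cite{Israel}, which fails in larger spaces \cite{DobMar}. A property is {\it generic} if it holds on a countable intersection of dense open subsets of $\Es$.

Given a model $\varphi$ and a {\it field} $\psi\in\Es$, set
\[
p(h):=P(\varphi+h\psi),\qquad w_\pm:=p'(0\pm).
\]
There is a {\it phase transition} at $h=0$ if $p$ is not analytic there. It is of {\it first order} if $w_-<w_+$. Under any equilibrium state of $\varphi$, the extensive observable $S_{\Lambda_n}\psi$ divided by $n^d$ satisfies a large deviation principle with speed $n^d$ and rate function \cite{FoOr,Olla}
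\[
I(w):=\sup_{h\in\Rl}\big\{hw-p(h)+p(0)\big\}.
\]
The zeros of $I$ form the interval $[w_-,w_+]$, called the {\it phase transition segment} in \cite{Zamparo}.

\section{Metastable Branches in Statistical Mechanics}
\label{sec:meta}

This section describes the two competing pictures of a first-order transition. Only the definitions at its end are used in the proofs.

\subsection{Mean-Field Models and Renewal Models}

Near a first-order transition of the Curie-Weiss model, the pressure is the larger of two analytic functions, one for each local minimum of the mean-field free energy. Both functions remain analytic when finitely many further couplings are turned on.

Renewal models retain one such branch. According to \cite{Zamparo}, the free energy of a constrained pinning model with a finite critical value $\beta_c$ of the pinning parameter is constant for $\beta<\beta_c$. It stays constant under small couplings to any finite family of bounded rewards. This branch continues through $\beta_c$ in all the couplings at once, whether the transition is continuous or not. Renewal models have many-body interactions of unbounded range. We shall see that no model of Sect.\ \ref{sec:models} behaves in this way.

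\subsection{The Droplet Theory by Andreev and Fisher}

Droplet theory assigns a weight of the form $\exp(-av^{(d-1)/d}-bhv)$ to a droplet of volume $v$ of the disfavored phase. The sum of these weights over $v$ is smooth for $h\ge0$, but its $k$th derivative at $0$ grows like $(k!)^{d/(d-1)}$ up to exponential factors. This is the growth that Isakov found in the Ising model \cite{Isakov}, whereas an analytic continuation would allow only $k!$.

For $s\ge0$ and $m\ge1$, we say that a function $f$ is {\it of class $\Gv(s,m)$} on an interval if it is infinitely differentiable there and
\[
|f^{(k)}|\le m^k(k!)^{1+s}\qquad\mbox{for all }k\ge1.
\]
By the Arzel\`a-Ascoli theorem this property passes to pointwise limits. The difference of two such functions is of class $\Gv(s,2m)$. We say that $f$ has a {\it droplet singularity} at $h_0$ if there are no $s<1/(d-1)$, $m\ge1$, and $\epsilon>0$ for which $f$ is of class $\Gv(s,m)$ on $(h_0,h_0+\epsilon)$ or on $(h_0-\epsilon,h_0)$. Thus a droplet singularity is at least as strong as the predicted one. In particular, it forbids analytic continuation through $h_0$ from either side.

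\section{Singularities of Pressures and Rate Functions}
\label{sec:main}

We first obtain droplet singularities generically in $\Es$. Next, we show that certain probabilities can be read off the Taylor coefficients of the pressure, and we use this to handle finitely many couplings of finite range. Continuum fluids are discussed last.

\subsection{Generic Fields and Generic Models}

The obstacle to making droplet theory rigorous is that the contribution of large droplets is tiny and might be cancelled by other terms. We avoid it by comparing two models that differ only by a term sensitive to droplets of one size. The following lemma, proved in \ref{app:unstable}, shows that the two pressures cannot both be regular. Category arguments in spaces of interactions go back to Gallavotti and Miracle-Sol\'e \cite{GalMir}. Dobrushin and Martirosyan \cite{DobMar} used many-body perturbations to destroy analyticity in spaces larger than $\Es$.

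\begin{lemma}
\label{lem:unstable}
Let $\varphi$ and $\psi$ be local with $w_-<w_+$. Let $\epsilon\in(0,1]$ and let $a$ be a function on $(0,\epsilon]$ with $h/A\le a(h)\le A$ for some constant $A$. There exist local $F_n\in\Es$, with $\|F_n\|\le e^{-n}$ for large $n$, such that the functions
\[
\Delta_n(h):=P\big(\varphi+h\psi+a(h)F_n\big)-P(\varphi+h\psi)
\]
have the following property. For all integers $q,m\ge1$ and all $0\le s<1/(q(d-1))$, the function $\zeta\mapsto\Delta_n(\zeta^q)$ is not of class $\Gv(s,m)$ on $[n^{-1/q},\epsilon]$ when $n$ is large enough.
\end{lemma}

The first consequence concerns an arbitrary point of phase coexistence.

\begin{theorem}
\label{th:field}
Let $\varphi$ be any local observable with more than one equilibrium state. For a generic field $\psi\in\Es$ we have $w_-<w_+$, and moreover:
\begin{enumerate}[{\upshape(a)}]
\item the function $h\mapsto P(\varphi+h\psi)$ has a droplet singularity at $h=0$;
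\item the rate function $I$ has no analytic continuation from the outside of $[w_-,w_+]$ through either endpoint.
\end{enumerate}
\end{theorem}

To prove the theorem, fix two distinct equilibrium states. The fields to which they give different expectations form the complement $O$ of a closed hyperplane, and $w_-<w_+$ on $O$ by (\ref{tangent}). For integers $q,m\ge1$ and rational $0\le s<1/(q(d-1))$, let $E$ be the set of $\psi\in\Es$ such that $\zeta\mapsto P(\varphi+\zeta^q\psi)$ is of class $\Gv(s,m)$ on $(0,1/m)$. This set is closed. If its interior were nonempty, then the interior would contain a local $\psi\in O$. Take $F_n$ from lemma \ref{lem:unstable} with $a(h):=h$ and $\epsilon:=1/(2m)$. For large $n$ both $\psi$ and $\psi+F_n$ would lie in $E$, so that $\Delta_n(\zeta^q)$ would be of class $\Gv(s,2m)$, against the lemma. Hence a generic $\psi$ lies in $O$ and in none of the countably many sets $E$ and $-E$. The case $q=1$ gives part (a).

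For part (b), suppose that $I$ agrees to the right of $w_+$ with a function $\tilde I$ analytic at $w_+$. If $\tilde I'(w_+)>0$, then $p$ is affine for small $h>0$, which part (a) excludes. Otherwise $\tilde I'$ vanishes at $w_+$ to some finite order $q$ with a positive leading coefficient, because $I>0$ to the right of $w_+$. Then $\zeta=\tilde I'(w)^{1/q}$ is an analytic local coordinate, with inverse $w(\zeta)$. Legendre duality gives $p(\zeta^q)-p(0)=\zeta^qw(\zeta)-\tilde I(w(\zeta))$ for small $\zeta>0$. The right-hand side is analytic at $0$, so $\psi$ belongs to one of the sets $E$ with $s=0$, a contradiction. The endpoint $w_-$ is treated by replacing $\psi$ with $-\psi$.

We can also prescribe the field, for instance the magnetization or the particle number, and let the model be generic.

\begin{theorem}
\label{th:model}
Let $\psi$ be any local observable. For a generic $\varphi\in\Es$, the functions $h\mapsto P(\varphi+h\psi)$ on $\Rl$ and $\beta\mapsto P(\beta\varphi)$ on $(0,\infty)$ have a droplet singularity at every point where they are not differentiable.
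\end{theorem}

Denote either function by $p_\varphi$. Fix an integer $m\ge1$, a rational $0\le s<1/(d-1)$, and a compact interval $Y$ in the domain of $p_\varphi$ with rational endpoints and length at most $1/(2m)$. Let $E$ now be the set of $\varphi$ for which there is $h_0\in Y$ such that $p_\varphi'$ jumps by at least $1/m$ at $h_0$ and $p_\varphi$ is of class $\Gv(s,m)$ on $(h_0,h_0+1/m)$. This set is closed, since $Y$ is compact and a lower bound on the jump survives limits of convex functions.

Suppose that a local $\varphi$, with its point $h_0$, is interior to $E$. Apply lemma \ref{lem:unstable} with $\epsilon:=1/(4m)$. In the first case we use the model $\varphi+h_0\psi$, the field $\psi$, and $a(h):=1$. In the second case we use the model $h_0\varphi$, the field $\varphi$, and $a(h):=h_0+h$. For large $n$ we have $\varphi+F_n\in E$, with some point $h_n\in Y$. By convexity, the second difference of $p_{\varphi+F_n}$ at $h_n$ with step $1/n$ is at least $1/(mn)$. If $h_n\ge h_0+1/n$, then it is at most $Cn^{-2}+Ce^{-n}$, because $p_\varphi''$ is bounded on $(h_0,h_0+1/m)$. Thus $h_0-1/(2m)\le h_n<h_0+1/n$ for large $n$. Both $p_\varphi$ and $p_{\varphi+F_n}$ are then of class $\Gv(s,m)$ on $[h_0+1/n,h_0+\epsilon]$, which contradicts the lemma with $q=1$. So $E$ is nowhere dense. Intervals to the left of $h_0$ are handled by reversing the field, with $a(h):=h_0-h$ and $\epsilon\le h_0/2$ in the second case. A countable union over $m$, $s$, and $Y$ completes the proof.

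\subsection{Reading Probabilities off the Pressure}
\label{sec:reading}

The perturbations $F_n$ have growing range. We now show that finitely many couplings of a fixed range already give access to events of arbitrary size. The construction uses two classical devices of symbolic dynamics: the exchange of patterns of equal weight (see, e.g., \cite{BurSte}) and Wang tiles \cite{Wang}.

Fix $r\ge1$. A {\it channel} is a pair $(i,c)$ with $i\in\{1,\ldots,d\}$ and $c\in\{-,0,+\}^{d-1}$, and $\mathcal{K}$ is the set of channels. Let $R$ be the least integer such that the {\it core} $\{2r+2,\ldots,R-2r-2\}^d$ has at least $2^{|\mathcal{K}|}$ sites. Note that $R-4r$ depends only on $d$. Label $2^{|\mathcal{K}|}$ sites of the core by the elements of $\{-1,1\}^{\mathcal{K}}$.

A configuration has a {\it cell} at $x$ if it equals $1$ on the boundary of the cube $x+\{0,\ldots,R\}^d$ and $0$ in its interior, apart from a single $1$ at a site $x+y$ with $y$ labeled. Let $J_x$ be the indicator of a cell at $x$. Let the {\it sign} $\tau_x^{i,c}$ be the $(i,c)$ component of the label of $y$ if $J_x=1$, and $0$ otherwise. The next lemma, proved in \ref{app:signs}, says that these signs behave as free Ising spins in every model of $\Bs_r$.

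\begin{lemma}
\label{lem:signs}
Let $\varphi\in\Bs_r$. Changing the label of a cell changes neither the energy, nor the set of cells, nor the label of any other cell. Consequently, a finite product of indicators $J_x$ and signs in which some sign appears exactly once has expectation zero in every equilibrium state of $\varphi$.
\end{lemma}

We couple the signs in two ways. In the {\it solid system} the {\it types} are all $\alpha\in\{-,0,+\}^d$, and every direction $i$ is {\it active} for every type. In the {\it hollow system} the type $(0,\ldots,0)$ is omitted, and $i$ is active for $\alpha$ when $\hat\alpha_i\ne(0,\ldots,0)$. Here $\hat\alpha_i$ is $\alpha$ with its $i$th entry deleted. With $e_i$ the $i$th unit vector, define in both systems
\[
f_\alpha:=J_0\prod_{i\ {\rm active},\ \alpha_i\ne+}\tau_0^{i,\hat\alpha_i}\prod_{i\ {\rm active},\ \alpha_i\ne-}\tau_{-Re_i}^{i,\hat\alpha_i}
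\]
and
\begin{equation}
V(t):=\ln\Big(1+\sum_\alpha t_\alpha f_\alpha\Big),\qquad\sum_\alpha|t_\alpha|<\frac12.
\label{defV}
\end{equation}
The map $V$ is holomorphic with values in $\Bs_R^{\Cx}$, is real for real $t$, and vanishes at $t=0$.

For $n\ge2$, let $t^{\nu(n)}$ be the monomial in which $t_\alpha$ has exponent $(n-1)^{z(\alpha)}$, where $z(\alpha)$ is the number of zeros in $\alpha$. Its degree is $(n+1)^d$ in the solid system and only $(n+1)^d-(n-1)^d\le Cn^{d-1}$ in the hollow system. Given an equilibrium state of $\varphi\in\Bs_r$, let $B_n$ be the probability that there is a cell at $Ry$ for every $y\in\{0,\ldots,n\}^d$. Let $A_n$ be the probability that there is a cell at $Ry$ for every $y$ in the boundary of $\{0,\ldots,n\}^d$. The following result is proved in \ref{app:tiles}.

\begin{proposition}
\label{prop:read}
Let $\varphi\in\Bs_r$ and suppose that $P$ is infinitely differentiable in a neighborhood of $\varphi$ in $\Bs_R$. Then the coefficient of $t^{\nu(n)}$ in the Taylor series of $P(\varphi+V(t))$ at $t=0$ is $A_n$ for the hollow system and $B_n$ for the solid system.
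\end{proposition}

The two probabilities are related through a partition function. The cells required by $A_n$ surround the cavity $\Gamma_n:=\{R+1,\ldots,nR-1\}^d$ without entering it. Outside $\Gamma_n$ and within distance $2r$ of it, they force the configuration $\eta$ that equals $1$ at the sites having a coordinate divisible by $R$ and $0$ elsewhere. Set $Z_n:=Z_{\Gamma_n}^\eta$. Given these cells, the event defining $B_n$ consists of $2^{|\mathcal{K}|(n-1)^d}$ fillings of the cavity, which all have the same energy by lemma \ref{lem:signs}. Therefore
\begin{equation}
A_n=B_n\,Z_n(\varphi)\,e^{-L_n(\varphi)},
\label{divide}
\end{equation}
where $L_n$ is an affine function on $\Bs_r$ with $|L_n(\varphi)|\le Cn^d(1+\|\varphi\|_\infty)$. Moreover, single-site conditional probabilities are bounded away from zero, so that
\begin{equation}
A_n\ge e^{-Cn^{d-1}}
\label{lower}
\end{equation}
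uniformly for $\varphi$ in bounded subsets of $\Bs_r$.

\subsection{Finitely Many Couplings}

Let $\varphi,\psi\in\Bs_r$, and let $D\subseteq\Cx$ be a connected open set containing a real point $h_0$. We say that {\it the pressure continues from $h_0$ along $D$} if there is a holomorphic function $G$ on an open subset of $\Bs_R^{\Cx}$ containing $\{\varphi+h\psi:h\in D\}$ that agrees with $P$ in a neighborhood of $\varphi+h_0\psi$ in $\Bs_R$.

Assume that this is the case. For $h\in D$, let $A_n(h)$ and $B_n(h)$ be the coefficients of $t^{\nu(n)}$ in $G(\varphi+h\psi+V(t))$ for the hollow and the solid system, respectively. They are holomorphic on $D$. On each compact subset of $D$, Cauchy's estimate on a fixed polydisc in $t$ gives
\begin{equation}
|A_n(h)|\le e^{Cn^{d-1}}.
\label{upper}
\end{equation}
For real $h$ near $h_0$, proposition \ref{prop:read} identifies these coefficients with the probabilities of Par.\ \ref{sec:reading} for the model $\varphi+h\psi$. Hence (\ref{lower}) holds at $h_0$, and (\ref{divide}) holds on the whole of $D$ by the identity theorem. Every zero of $Z_n(\varphi+h\psi)$ in $D$ is thus a zero of $A_n(h)$ of at least the same multiplicity. By (\ref{lower}), (\ref{upper}), and part (a) of proposition \ref{prop:zeros} in \ref{app:tools}, each compact set contains only $O(n^{d-1})$ of these zeros.

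Now $|Z_n(\varphi+h\psi)|\le e^{Cn^d}$ on compact sets, and $|\Gamma_n|^{-1}\ln Z_n(\varphi+h\psi)$ tends to $p(h)$ for real $h$. Part (b) of proposition \ref{prop:zeros} provides a harmonic function $u$ on $D$ with $u=p$ and $2\partial u=p'$ on $D\cap\Rl$. The holomorphic functions $2\partial u$ and $\frac{d}{dh}G(\varphi+h\psi)$ agree on a real interval around $h_0$, and hence on $D$. It follows that $u(h)-{\rm Re}\,G(\varphi+h\psi)$ is constant, and it vanishes at $h_0$. This establishes our main result on finite-range couplings.

\begin{theorem}
\label{th:finite}
Let $d\ge2$ and $r\ge1$, let $R$ be as in Par.\ \ref{sec:reading}, and let $\varphi,\psi\in\Bs_r$ be arbitrary. Suppose that the pressure continues from $h_0$ along $D$, with continuation $G$. Then:
\begin{enumerate}[{\upshape(a)}]
\item $Z_n(\varphi+h\psi)$ has $O(n^{d-1})$ zeros in each compact subset of $D$;
\item ${\rm Re}\,G(\varphi+h\psi)=P(\varphi+h\psi)$ for every real $h\in D$.
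\end{enumerate}
In particular, $D$ contains no phase transition of any order.
\end{theorem}

Taking for $D$ a neighborhood of a real segment, we see that no phase can be continued up to and through a transition point. Taking a domain that passes around the transition, we see that Langer's procedure cannot produce a metastable pressure that is analytic in the couplings of $\Bs_R$: the real part of any such continuation is the pressure of the stable phase. Part (a) is a converse to the Yang-Lee criterion \cite{YangLee}. Dobrushin and Shlosman \cite{DobShl} related zeros to the analyticity of finite-volume quantities, whereas here the hypothesis involves only the infinite-volume pressure.

The same mechanism gives information along single finite-range fields. We say that $\psi\in\Bs_r$ {\it selects a smooth phase} of $\varphi\in\Bs_r$ if there are an open cone $\mathcal{C}\subseteq\Bs_R$ containing $\psi$ and a number $\epsilon>0$ such that $P$ is infinitely differentiable on $\{\varphi+g:g\in\mathcal{C},\ \|g\|_\infty<\epsilon\}$ and each of its derivatives has a limit at $\varphi$. This is the situation envisaged by droplet theory. The one-sided Taylor coefficients
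\[
c_k(g):=\frac{1}{k!}\lim_{h\downarrow0}\frac{d^k}{dh^k}P(\varphi+hg),\qquad g\in\mathcal{C},
\]
are then homogeneous polynomials of degree $k$ in $g$. The next theorem is proved in \ref{app:taylor}.

\begin{theorem}
\label{th:taylor}
Suppose that $\psi\in\Bs_r$ selects a smooth phase of $\varphi\in\Bs_r$ and that $h\mapsto P(\varphi+h\psi)$ has a phase transition at $h=0$. Then, for Lebesgue-almost every $g\in\mathcal{C}$:
\begin{enumerate}[{\upshape(a)}]
\item the series $\sum_kc_k(g)h^k$ has radius of convergence zero;
\item if the transition is of first order, then
\[
\limsup_{k\uparrow\infty}\frac{\ln|c_k(g)|}{k\ln k}\ge\frac1d.
\]
\end{enumerate}
\end{theorem}

Droplet theory predicts $1/(d-1)$ in place of $1/d$ in part (b). We reach that exponent only in the setting of theorems \ref{th:field} and \ref{th:model}.

\subsection{Mayer's Theory of Condensation}

To conclude, we apply the counting of zeros to the system for which the question was first raised. Consider a classical gas in $\Rl^d$ at a fixed temperature, with a translation-invariant, stable pair potential that vanishes beyond distance $r$. Let $\Xi_n(z)$ be the grand partition function in $Q_n:=[0,n]^d$ at activity $z$.

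We use the following facts from chapters 3 and 4 of \cite{Ruelle}. Stability gives $|\Xi_n(z)|\le e^{C|z|n^d}$, and the pressure $\pi(z):=\lim_nn^{-d}\ln\Xi_n(z)$ exists and is continuous for $z>0$. For small $|z|$, the finite-volume $k$-point correlation functions are bounded by $C^k$ and converge to the sums $\rho_k(z;x_1,\ldots,x_k)$ of their Mayer series, and $\rho_1(z)=z\pi'(z)$.

\begin{theorem}
\label{th:fluid}
Let $D\subseteq\Cx$ be a connected open set containing $0$. Suppose that all the $\rho_k$ extend holomorphically in $z$ to $D$, and that on each compact subset of $D$ they obey a bound $|\rho_k|\le C^k$, uniformly in $k$ and in the positions. Then $\pi$ is analytic on $D\cap(0,\infty)$ and $\rho_1(z)=z\pi'(z)$ there.
\end{theorem}

Indeed, for a bounded Borel set $W$ define
\[
E_W(z):=1+\sum_{k\ge1}\frac{(-1)^k}{k!}\int_{W^k}\rho_k(z;x_1,\ldots,x_k)\,dx_1\cdots dx_k.
\]
This function is holomorphic on $D$, equals $1$ at $z=0$, and is bounded by $e^{C|W|}$ on compact sets. For small $z>0$ it is the infinite-volume limit of the probability that $W$ contains no particle. Let $W_n$ be the shell of thickness $r$ around $Q_n$. An empty shell decouples $Q_n$ from the exterior, so $E_{W_n}=E_{W_n\cup Q_n}\Xi_n$ for small $z>0$, and hence on $D$. Since $|W_n|\le Cn^{d-1}$, part (a) of proposition \ref{prop:zeros} shows that $\Xi_n$ has $O(n^{d-1})$ zeros in each compact subset of $D$. Part (b) gives a harmonic $u$ on $D$ with $u=\pi$ and $2\partial u=\pi'$ on $D\cap(0,\infty)$. The identity $2z\,\partial u=\rho_1$ extends from small $z>0$ to $D$, which proves the theorem.

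Thus the correlation functions of the gas, as a family obeying a Ruelle bound, cannot be continued past the condensation point. In contrast to \cite{LanRue}, no positivity is required of the continuation.

\appendix

\section{Tools from Complex Analysis}
\label{app:tools}

Part (a) of the first proposition is Bernstein's inequality \cite{Ransford}, and part (b) is due to Brudnyi and Ganzburg \cite{BruGan}.

\begin{proposition}
\label{prop:poly}
Let $Q$ be a polynomial of degree at most $k$.
\begin{enumerate}[{\upshape(a)}]
\item In one variable, $|Q(z)|\le|z+\sqrt{z^2-1}|^k\sup_{[-1,1]}|Q|$ for all $z\in\Cx$, the root being chosen so that the modulus on the right is at least $1$.
\item In $j$ real variables, $\sup_B|Q|\le(4j|B|/|E|)^k\sup_E|Q|$ for every convex body $B$ and every measurable $E\subseteq B$ of positive volume.
\end{enumerate}
\end{proposition}

In the second proposition zeros are counted with multiplicity and $\partial$ is the holomorphic derivative.

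\begin{proposition}
\label{prop:zeros}
Let $f_n$ be holomorphic on a connected open set $D$ and let $\gamma_n>0$. Suppose that the functions $u_n:=\gamma_n^{-1}\ln|f_n|$ are uniformly bounded above on compact sets and bounded below at one point.
\begin{enumerate}[{\upshape(a)}]
\item The function $f_n$ has $O(\gamma_n)$ zeros in each compact subset of $D$.
\item Suppose further that the $f_n$ are entire and real on $\Rl$, that they have $o(\gamma_n)$ zeros in each compact subset of $D$, and that $u_n$ converges pointwise to a continuous function $p$ on an open subset $Y$ of $D\cap\Rl$. Then there is a harmonic function $u$ on $D$ with $u=p$ and $2\partial u=p'$ on $Y$. In particular, $p$ is analytic on $Y$.
\end{enumerate}
\end{proposition}

The $u_n$ are subharmonic. By theorem 4.1.9 of \cite{Hormander}, every subsequence has a further subsequence that converges in $L^1_{\rm loc}(D)$ to a subharmonic function $u$, and along it $\limsup u_n=u$ almost everywhere. The Laplacian of $u_n$ is $2\pi/\gamma_n$ times the counting measure of the zeros of $f_n$, which gives part (a). In part (b), the Laplacian of $u$ vanishes, so $u$ is harmonic. By the Brelot-Cartan theorem (\cite{Ransford}, section 3.4), $\limsup u_n$ agrees outside a polar set with a subharmonic function, which must be $u$. A polar set meets $\Rl$ in a set of length zero, so $u=p$ on $Y$ by continuity. Finally, near a point of $Y$ the function $u$ is even in the imaginary part, because each $u_n$ is. Hence $2\partial u=p'$ there.

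\section{Proof of lemma \ref{lem:unstable}}
\label{app:unstable}

Let $\varphi,\psi\in\Bs_r$ and let $K\ge1$ be a constant to be chosen later. For $n\ge K$ put $u:=K/n$ and $N:=un^d=Kn^{d-1}$, so that $N\ge n$. Expand
\[
e^{-uS_{\Lambda_n}\psi}=\sum_{X\subseteq\Lambda_n}\prod_{x\in X}\big(e^{-u\psi\circ\theta_x}-1\big).
\]
The term indexed by $X$ is bounded by $(Cu)^{|X|}$ and depends on at most $(2r+1)^d|X|$ spins, all in $\{-r,\ldots,n+r\}^d$. The expansion therefore defines an element of $\Es$ with norm at most $e^{Cn}(1+Cu)^{n^d}\le e^{C_0N}$, where $C_0$ does not depend on $K$. Set
\[
b:=C_0+1,\qquad F_n:=e^{-bN-uS_{\Lambda_n}\psi}.
\]
Then $F_n>0$ and $\|F_n\|\le e^{-N}\le e^{-n}$.

\subsection*{Size of $\Delta_n$}

Let $h\in(0,\epsilon]$, and let $\mu_0$ and $\mu_1$ be equilibrium states of $\varphi+h\psi$ and of $\varphi+h\psi+a(h)F_n$. Applying (\ref{tangent}) to each of them gives
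\[
a(h)\,\mu_0(F_n)\le\Delta_n(h)\le a(h)\,\mu_1(F_n).
\]
At most $(2n+2r)^d$ translates of $F_n$ depend on the spins in $\Lambda_n$, and each is bounded by $e^{-n}$. For large $n$, the conditional probabilities of $\mu_1$ in $\Lambda_n$ are thus within a factor $2$ of those of $\mu_0$. The bound (\ref{laplace}) depends only on these conditional probabilities. Hence
\begin{equation}
\fl\qquad
\ln\Delta_n(h)=\ln a(h)-bN+n^d\big[p(h-u)-p(h)\big]+O(n^{d-1}),
\label{sizeDelta}
\end{equation}
uniformly in $h$ and with an implied constant independent of $K$.

By convexity, $p(h-u)-p(h)\le-uw_+$ for $h\ge u$. At $h=1/n$ we have instead
\[
\fl\qquad
p(h-u)-p(h)\ge p(-u)-p(0)-\frac{2\|\psi\|_\infty}{n}\ge-uw_--\frac{2\|\psi\|_\infty}{n}.
\]
So there is $C_1$, independent of $K$, such that for large $n$
\begin{eqnarray}
\fl\qquad
0<\Delta_n(h)\le M_n:=e^{-(b+w_+)N+C_1n^{d-1}}\qquad\mbox{for }u\le h\le\epsilon,\label{small}\\
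\fl\qquad
\Delta_n(1/n)\ge e^{-(b+w_-)N-C_1n^{d-1}}.\nonumber
\end{eqnarray}
We now fix $K\ge4C_1/(w_+-w_-)$ and obtain
\begin{equation}
\Delta_n(1/n)\ge M_n\,e^{(w_+-w_-)N/2}.
\label{large}
\end{equation}

\subsection*{Extrapolation}

Put $\zeta_0:=n^{-1/q}$ and $\zeta_1:=u^{1/q}$. Suppose that $\Delta_n(\zeta^q)$ is of class $\Gv(s,m)$ on $[\zeta_0,\epsilon]$ for infinitely many $n$. Define
\[
k:=\big\lceil(b+\|\psi\|_\infty)N\big\rceil,\qquad\rho:=\frac{\epsilon}{e\,m\,k^s}.
\]
We have $\zeta_1/\rho=O(n^{s(d-1)-1/q})$, which tends to zero. We also have $e^{-k}\le M_n$ because $w_+\le\|\psi\|_\infty$.

Let $Q$ be the Taylor polynomial of degree $k-1$ of $\Delta_n(\zeta^q)$ at $\zeta_0$. On $[\zeta_0,\rho]$ the remainder is at most $m^k(k!)^s\rho^k\le e^{-k}$. By (\ref{small}), $|Q|\le2M_n$ on $[\zeta_1,\rho]$. The increasing affine map from this interval onto $[-1,1]$ sends $\zeta_0$ to $-1-o(1)$. Part (a) of proposition \ref{prop:poly} then yields
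\[
\Delta_n(1/n)=Q(\zeta_0)\le2M_n\,e^{o(k)}=M_n\,e^{o(N)},
\]
which contradicts (\ref{large}).

\section{Proof of lemma \ref{lem:signs}}
\label{app:signs}

The core is at distance greater than $2r$ from the boundary of its cube. The energy needed to insert the interior $1$ of a cell is therefore the energy needed to insert a $1$ into the configuration of all zeros. By translation invariance it does not depend on the position.

Next, suppose that there are cells at $x$ and at $x+v$ with $v\ne0$. We claim that the cube of the second misses the core of the first. Otherwise $|v_j|\le R-2$ for all $j$. Take $x=0$ and choose $i$ with $v_i\ne0$. One of the two faces of the second cube orthogonal to $e_i$ has its $i$th coordinate in $\{1,\ldots,R-1\}$. For each $j\ne i$, the interval $\{v_j,\ldots,v_j+R\}$ shares at least two points with $\{1,\ldots,R-1\}$. This face thus places at least $2^{d-1}\ge2$ ones in the interior of the first cube, which is impossible.

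A change of the label at $x$ alters only the core at $x$, and there is a cell at $x$ both before and after the change. By the claim, no other cell is destroyed, created, or relabeled.

Finally, consider the involution that reverses $\tau_x^{i,c}$ when $J_x=1$ and is the identity otherwise. It acts in a fixed finite region and preserves the energy, so it preserves every equilibrium state. It changes the sign of any product in which $\tau_x^{i,c}$ appears exactly once.

\section{Proof of proposition \ref{prop:read}}
\label{app:tiles}

The argument covers both systems. Let $\mu$ be the given equilibrium state.

\subsection*{Tilings}

An assignment of types $\alpha(x)$ to the sites of a nonempty finite set $T\subset\Zd$ is a {\it tiling} if two conditions are met whenever $x\in T$ and $i$ is active for $\alpha(x)$:
\begin{enumerate}[{\upshape(i)}]
\item if $\alpha_i(x)\ne+$, then $y:=x+Re_i$ lies in $T$, $\hat\alpha_i(y)=\hat\alpha_i(x)$, and $\alpha_i(y)\ne-$;
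\item if $\alpha_i(x)\ne-$, then $y:=x-Re_i$ lies in $T$, $\hat\alpha_i(y)=\hat\alpha_i(x)$, and $\alpha_i(y)\ne+$.
\end{enumerate}
In the product $\prod_{x\in T}f_{\alpha(x)}\circ\theta_x$, the sign $\tau_x^{i,c}$ can come only from the factors at $x$ and at $x+Re_i$. The assignment is a tiling exactly when every sign that appears does so twice. In that case the product equals $J_T:=\prod_{x\in T}J_x$. In every other case its expectation vanishes by lemma \ref{lem:signs}. Definition (\ref{defV}) therefore gives
\begin{equation}
\mu\big(e^{S_\Lambda V(t)}\big)=1+\sum_{{\rm tilings},\ T\subseteq\Lambda}\mu(J_T)\prod_{x\in T}t_{\alpha(x)}.
\label{expansion}
\end{equation}

\subsection*{Geometry}

Whether $i$ is active depends only on $\hat\alpha_i$. Since $T$ is finite, each site of a tiling lies, for each active direction $i$, in a {\it row} of sites with spacing $Re_i$ along which $\hat\alpha_i$ is constant and $\alpha_i$ reads $-,0,\ldots,0,+$. Call a type with no zero entry a {\it corner}. A direction with $\alpha_i=0$ is always active, and at a corner all directions are active because $d\ge2$. Moving along rows, we can thus go from any site to a corner, and then to a site of type $o:=(-,\ldots,-)$. It follows that every tiling contains a site of type $o$. It also follows that a tiling with exactly one such site is a connected subset of a translate of $R\Zd$. If that site is the origin, we call the tiling {\it rooted}. There are at most $C^j$ rooted tilings with $j$ sites.

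The {\it standard tiling} gives to $Ry$, for $y\in\{0,\ldots,n\}^d$, the type whose $i$th entry is $-$, $0$, or $+$ according as $y_i=0$, $0<y_i<n$, or $y_i=n$. Interior points $y$ are omitted in the hollow system. We claim that it is the only rooted tiling with monomial $t^{\nu(n)}$.

Indeed, such a tiling has each corner exactly once. Let $\alpha$ have a single zero, at position $i$. All $n-1$ sites of type $\alpha$ lie in the row joining the two corners obtained by replacing this zero with $-$ and with $+$. These two corners therefore differ by $nRe_i$, so all corners are in their standard positions. We proceed by induction on $z(\alpha)$. A site of type $\alpha$ with $\alpha_i=0$ lies strictly between the two ends of its row in direction $i$. These ends have one zero less and occupy standard positions for their types. Hence the site occupies one of the $(n-1)^{z(\alpha)}$ standard positions for $\alpha$. Since there are $(n-1)^{z(\alpha)}$ sites of this type, all such positions are filled. This proves the claim.

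\subsection*{The derivative in $t_o$}

Take $t$ real and small, and set $g_j(t):=j^{-d}\ln\mu(e^{S_{\Lambda_j}V(t)})$. By (\ref{laplace}), $g_j(t)$ tends to $P(\varphi+V(t))-P(\varphi)$ as $j\uparrow\infty$. The second derivative of $g_j$ in $t_o$ is a nonnegative variance term plus an average of $\partial^2V/\partial t_o^2\ge-4$. Thus $g_j+2t_o^2$ is convex in $t_o$. The limit is differentiable by hypothesis, so the derivatives in $t_o$ converge as well.

At $t_o=0$ the right-hand side of (\ref{expansion}) equals $1$, and its derivative in $t_o$ is a sum over translates of rooted tilings. Translation invariance and dominated convergence give
\[
\frac{\partial}{\partial t_o}P(\varphi+V(t))\bigg|_{t_o=0}=\sum_{\rm rooted\ tilings}\mu(J_T)\prod_{x\in T\setminus\{0\}}t_{\alpha(x)},
\]
where the power series converges absolutely for small $t$. The monomial $t^{\nu(n)}$ is linear in $t_o$. Its Taylor coefficient in $P(\varphi+V(t))$ is therefore $\mu(J_T)$ for the standard tiling, which is $A_n$ in the hollow system and $B_n$ in the solid system.

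\section{Proof of theorem \ref{th:taylor}}
\label{app:taylor}

Suppose that one of the two assertions fails. Then there are a bounded set of $g$ of positive measure and a constant $C$ such that $|c_k(g)|\le(Ck^s)^k$ on this set for all $k\ge1$. Here $s=0$ for part (a), and $s$ is some number in $(0,1/d)$ for part (b). By part (b) of proposition \ref{prop:poly}, the same bound with a larger $C$ holds on any fixed ball of $\Bs_R$. Applying part (a) of that proposition to $z\mapsto c_k(g+zg')$ at the imaginary unit extends it to the unit ball of $\Bs_R^{\Cx}$.

Consider the formal power series $\sum_kc_k(h\psi+V(t))$ in $(h,t)$. Only $c_1,\ldots,c_k$ contribute to its terms of total degree $k\ge1$. Cauchy's estimate on a fixed polydisc therefore bounds the coefficients of total degree $k$ by $(C_2k^s)^k$, for some $C_2\ge1$.

For small $h>0$, proposition \ref{prop:read} applies to $\varphi+h\psi$. By the chain rule and the smoothness hypothesis, the probabilities $A_n(h)$ and $B_n(h)$ are infinitely differentiable up to $h=0$. Their Taylor series $\sum_ja_jh^j$ and $\sum_jb_jh^j$ are the coefficients of $t^{\nu(n)}$ in the above formal series for the two systems. Denoting the degrees of this monomial by $N_A\le Cn^{d-1}$ and $N_B\le Cn^d$, we obtain
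\begin{equation}
\fl\qquad
|a_j|\le\big[C_2(j+N_A)^s\big]^{j+N_A},\qquad|b_j|\le\big[C_2(j+N_B)^s\big]^{j+N_B}.
\label{coeff}
\end{equation}
Moreover, $a_0\ge e^{-Cn^{d-1}}$ by (\ref{lower}). With $\tilde Z_n(h):=Z_n(\varphi+h\psi)e^{-L_n(\varphi+h\psi)}$, identity (\ref{divide}) gives
\begin{equation}
\sum_ja_jh^j=\tilde Z_n(h)\sum_jb_jh^j
\label{formal}
\end{equation}
in the sense of formal power series.

\subsection*{Part {\upshape(a)}}

For $s=0$, both series converge on the disc $D:=\{|h|<1/(2C_2)\}$, where the first is bounded by $e^{Cn^{d-1}}$. By (\ref{formal}) and part (a) of proposition \ref{prop:zeros}, $Z_n(\varphi+h\psi)$ has $O(n^{d-1})$ zeros in each compact subset of $D$. Part (b) of that proposition shows that $p$ is analytic at $0$, contrary to the hypothesis.

\subsection*{Part {\upshape(b)}}

Put $M:=\lceil n^d\ln^2n\rceil$ and $\rho:=1/[16C_2(2M)^s]$. Since $0<s<1/d$, we have
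\begin{equation}
\rho\to0,\qquad n^{d-1}\ln n=o(\rho n^d).
\label{scales}
\end{equation}
Let $A^M$ and $B^M$ be the two series truncated to $j<M$. For large $n$ and $|h|\le8\rho$, the bounds (\ref{coeff}) give $|A^M|\le e^{Cn^{d-1}\ln n}$ and $|B^M|\le e^{Cn^d\ln n}$, while $|\tilde Z_n|\le e^{Cn^d}$. By (\ref{formal}), the entire function $A^M-\tilde Z_nB^M$ vanishes at $0$ to order at least $M$. The Schwarz lemma bounds it by $2^{-M}e^{Cn^d\ln n}\le1$ on $|h|\le4\rho$.

Hence $|\tilde Z_nB^M|\le e^{Cn^{d-1}\ln n}$ on $|h|\le4\rho$, and the value of $\tilde Z_nB^M$ at $0$ is $a_0\ge e^{-Cn^{d-1}}$. By Jensen's formula, $\tilde Z_n$ has at most $Cn^{d-1}\ln n$ zeros in $|h|\le2\rho$.

Now set $f_n(\zeta):=Z_n(\varphi+\rho\zeta\psi)/Z_n(\varphi)$ and $\gamma_n:=\rho|\Gamma_n|$. Then $f_n(0)=1$ and $|f_n(\zeta)|\le e^{C\gamma_n|\zeta|}$. By (\ref{scales}), $f_n$ has $o(\gamma_n)$ zeros in $|\zeta|<2$. For real $\zeta$, (\ref{finitesize}) and (\ref{scales}) yield
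\[
\fl\qquad
\frac{\ln f_n(\zeta)}{\gamma_n}=\frac{p(\rho\zeta)-p(0)}{\rho}+o(1)\longrightarrow\max\{w_-\zeta,w_+\zeta\}.
\]
By part (b) of proposition \ref{prop:zeros}, this limit is analytic on $(-2,2)$. That is impossible when $w_-<w_+$.

\end{document}
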